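\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Disjoint minimal graphs]{Minimal graphs with zero boundary values and a conjecture of Meeks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimal graphs over unbounded domains that vanish on the boundary, regarding them as hypersurfaces in hyperbolic space. In dimension two, we show that they are hyperbolically convex. Using the horospheres that touch them from below, we deduce that their domains have logarithmic density larger than $1/3$. Hence the plane carries at most two disjoint graphs of this kind. We also prove, in every dimension, that two disjoint graphs cannot both grow sublinearly. These results establish both parts of the connected graph conjecture of Meeks.
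\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subsetneq\R^n$, $n\ge2$, be a connected open set, and consider the problem
\begin{equation}\label{MSE}
\left\{\begin{array}{ll}
\diver\left(\dfrac{Du}{\sqrt{1+|Du|^2}}\right)=0 & \text{on }\,\Omega,\\[0.4cm]
u>0 & \text{on }\,\Omega,\\[0.1cm]
u=0 & \text{on }\,\partial\Omega .
\end{array}\right.
\end{equation}
By the maximum principle, a solution can exist only if $\Omega$ is unbounded. For the Laplace equation, every planar sector supports a positive solution with zero boundary values, so the plane carries arbitrarily many of them with disjoint supports. Minimal graphs are more rigid: Nitsche \cite{nitsche} showed that \eqref{MSE} has no solution if $\Omega\subset\R^2$ lies in a sector of opening less than $\pi$. One is thus led to ask how many disjoint domains can support a solution.

\begin{definition}
We call $(\Omega,u)$ an \emph{admissible pair} in $\R^n$ if $\Omega\subsetneq\R^n$ is a connected open set and $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ solves \eqref{MSE}. We always extend $u$ by zero outside $\Omega$. Admissible pairs are \emph{disjoint} if their domains are pairwise disjoint.
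\end{definition}

No assumption is made on the regularity of $\partial\Omega$, on the topology of $\Omega$, or on the growth of $u$. The \emph{connected graph conjecture} of Meeks, see \cite{meeksperez}, consists of two statements about a minimal graph with zero boundary values over a proper, possibly disconnected, open subset of $\R^2$:
\begin{enumerate}[\rm(I)]
\item the graph has at most two non-planar components;
\smallskip
\item if it has sublinear growth, then it has at most one non-planar component.
\end{enumerate}

\begin{remark}
We briefly recall the earlier work on this problem.
\begin{enumerate}[\rm(1)]
\item The question arose in the proof of the uniqueness of the helicoid by Meeks \& Rosenberg \cite{meeksros}, who showed that the number of components is finite under a gradient bound. Li \& Wang \cite{liwang} removed the gradient bound and obtained an estimate depending only on $n$.
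\smallskip
\item Tkachev \cite{tkachev} improved this estimate to $e(n+1)^2$, and to \emph{three} when $n=2$. To our knowledge, this is the best result towards (I).
\smallskip
\item Spruck \cite{spruck} studied solutions whose growth is sublinear in a suitably strong sense. In this class he proved (I), and he proved (II) when the order of growth is less than one. Weitsman \cite{weitsman1} related the order of growth to the asymptotic angle for domains bounded by a Jordan arc.
\end{enumerate}
\end{remark}

In this paper we prove both statements, the second one in all dimensions.

\begin{mythm}[Number of disjoint graphs]\label{teoA}
There do not exist three disjoint admissible pairs in $\R^2$.
\end{mythm}

\begin{mythm}[Sublinear growth]\label{teoB}
If $(\Omega_1,u_1)$ and $(\Omega_2,u_2)$ are disjoint admissible pairs in $\R^n$, $n\ge2$, then
$$
\liminf_{R\to\infty}\ \frac1R\,\max_{|x|\le R}\,\max\{u_1(x),u_2(x)\}>0 .
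$$
\end{mythm}

If $u$ is any solution with zero boundary values, possibly changing sign, then each component of $\{u\neq0\}$, together with the restriction of $|u|$, is an admissible pair. Hence Theorems \ref{teoA} and \ref{teoB} imply (I) and (II). Both are sharp, as shown by $u=|x_1|$ on $\{x_1\ne0\}$.

We share our hyperbolic setting with the work of Mari, Rocha de Oliveira, Savas-Halilaj \& Sodr\'e de Sena \cite{MRSS}. They treat solitons of the mean curvature flow in the half-space model
$$
\h^{n+1}=\big\{(x,z)\in\R^n\times\R: z>0\big\},\qquad \mathrm{g}_{\h}=z^{-2}\big(|\di x|^2+\di z^2\big),
$$
as minimal hypersurfaces for a conformal metric, the Ilmanen metric, and control them by sliding hemispheres centered at the boundary at infinity. This correspondence can also be read in the opposite direction. The Euclidean metric is the Ilmanen metric of the potential $n\log z$. Therefore, the graph of an admissible pair is a properly embedded gradient soliton of $\h^{n+1}$, and \eqref{MSE} is a Dirichlet problem at infinity. We compare the graph with hemispheres and horospheres. For $n=2$ the comparison turns out to be exact.

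\begin{mythm}[Hyperbolic convexity]\label{teoC}
Let $(\Omega,u)$ be an admissible pair in $\R^2$, and let $\pm k$, $k\ge0$, be the Euclidean principal curvatures of its graph. Then
\begin{equation}\label{curvest}
k\le\frac{1}{u\sqrt{1+|Du|^2}}\qquad\text{on }\,\Omega,
\end{equation}
and the function $u^2+|x|^2$ is convex on $\R^2$. In particular, the graph lies above every hemisphere that is centered on $\{z=0\}$ and tangent to it.
\end{mythm}

Theorem \ref{teoC} allows us to parametrize the graph by the horospheres that touch it from below. Their Euclidean radii define a $1$-Lipschitz function $U$ on $\Omega$, which satisfies an energy inequality with a universal constant, however steep the graph may be. This leads to the following estimate, of which Theorem \ref{teoA} is an immediate consequence. We denote by $B_R$ the disc of radius $R$ centered at the origin.

\begin{mythm}[Density of the domain]\label{teoD}
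There exists a universal constant $\vartheta>2\pi/3$ with the following property. For every admissible pair $(\Omega,u)$ in $\R^2$ there is a constant $C$ such that
$$
\int_{\Omega\cap (B_R\setminus B_1)}\frac{\di x}{|x|^2}\ \ge\ \vartheta\log R-C\qquad\text{for all }\,R\ge1 .
$$
\end{mythm}

\begin{remark}
Some comments on these results and on their proofs are in order.
\begin{enumerate}[\rm(1)]
\item Estimate \eqref{curvest} is sharp, see Example \ref{excat}. The closest result we know is the bound of Weitsman \cite{weitsman2} on the curvature of the level curves, for domains bounded by a Jordan arc. Our proof follows Ahlfors' proof of the Schwarz lemma \cite{ahlfors}. The description of hyperbolic convexity in terms of $u^2+|x|^2$ is standard, see \cite{GSS}, and the representation of a surface as an envelope of horospheres is due to Epstein \cite{epstein}.
\smallskip
\item Unlike Nitsche's theorem, Theorem \ref{teoD} places no restriction on the shape of $\Omega$, which may for instance spiral. We expect the optimal constant to be $\vartheta=\pi$, but we do not prove this. The passage from the energy inequality to Theorem \ref{teoD} is a version of Carleman's method \cite{carleman}, with weights in the style of Agmon \cite{agmon}.
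\smallskip
\item For harmonic functions, Theorem \ref{teoB} follows from the monotonicity formula of Alt, Caffarelli \& Friedman \cite{ACF}. We replace the formula by a maximum principle for a perturbation of the hyperbolic distance between the two graphs. The technique of coupling two points by a reflection is borrowed from \cite{ishiilions,brendle}.
\end{enumerate}
\end{remark}

The paper is organized in four further sections. Section \ref{sec2} collects the basic formulas. Section \ref{sec3} contains the proof of Theorem \ref{teoC} and the construction of $U$. Theorems \ref{teoD} and \ref{teoA} are proved in Section \ref{sec4}, and Theorem \ref{teoB} in Section \ref{sec5}, which is independent of Sections \ref{sec3} and \ref{sec4}.

\section{Preliminaries}\label{sec2}

Metric quantities are Euclidean unless otherwise stated.

\subsection{Basic formulas}
Let $(\Omega,u)$ be an admissible pair in $\R^n$ and set
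$$
\Sigma=\{(x,u(x)):x\in\Omega\},\qquad \mathcal{E}=\{(x,z):0<z<u(x)\}.
$$
Since $u$ is continuous and vanishes outside $\Omega$, the graph $\Sigma$ is closed in the open half-space $\{z>0\}$. We denote by $\partial_z$ the vertical unit vector, by $N$ the upward unit normal of $\Sigma$, by $A=-\di N$ the shape operator, and we set
$$
\nu=\langle N,\partial_z\rangle=(1+|Du|^2)^{-1/2}\in(0,1].
$$
The symbols $\nabla$, $\Delta$ and $\diver_\Sigma$ refer to the induced metric of $\Sigma$, while $D$ is the gradient in $\R^n$ or $\R^{n+1}$.

Suppose now that $n=2$, so that $A^2=k^2I$. We shall use the classical identities
\begin{equation}\label{basic}
\Delta z=0,\qquad|\nabla z|^2=1-\nu^2,\qquad\nabla\nu=-A\nabla z,\qquad\Delta\nu=-2k^2\nu,
\end{equation}
as well as Simons' identity, which for a minimal surface in $\R^3$ reads
\begin{equation}\label{simons}
\Delta\log k=-2k^2\qquad\text{where }\,k>0;
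\end{equation}
see for example \cite{CM}. From \eqref{basic} we get $|\nabla\nu|^2=k^2(1-\nu^2)$, and therefore
\begin{equation}\label{logs}
\Delta\log z=-\frac{1-\nu^2}{z^2},\qquad
\Delta\log\nu=-2k^2-\frac{1-\nu^2}{\nu^2}\,k^2,\qquad
\Delta\log(1+\nu)=-k^2 .
\end{equation}

\subsection{The graph as a surface in hyperbolic space}
The principal curvatures of $\Sigma$ with respect to $\mathrm{g}_\h$ are $\nu\pm zk$. Inequality \eqref{curvest} can be written as $zk\le\nu$, so it says precisely that both of them are non-negative.

\begin{example}\label{excat}
The function $u=(\cosh^2x_1-x_2^2)^{1/2}$ on $\Omega=\{|x_2|<\cosh x_1\}$ describes the upper half of a catenoid with horizontal axis. Here $u^2+|x|^2=\cosh^2x_1+x_1^2$ has degenerate Hessian. By formula \eqref{hessian} below, equality holds in \eqref{curvest} at every point. For $c\ge1$, the function $u-c$ on the two components of $\{u>c\}$ gives two disjoint admissible pairs which are not affine.
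\end{example}

\section{Hemispheres and horospheres}\label{sec3}

In this section and in the next one, $(\Omega,u)$ is an admissible pair in $\R^2$.

\subsection{Proof of Theorem \ref{teoC}}
Consider the continuous function $q=zk/\nu$ on $\Sigma$.

\smallskip
{\bf Claim 1:} {\em $q\le1$ on $\Sigma$.}

{\em Proof of the claim.} Fix $\delta>0$ and let $q_\delta=q(1+\nu)^{-\delta}$. By \eqref{simons} and \eqref{logs}, wherever $k>0$ we have
$$
z^2\Delta\log q_\delta=(1-\nu^2)(q^2-1)+\delta\nu^2q^2 .
$$
Thus, setting $c_\delta=\min\{\delta,\,1-(1+\delta)^{-2}\}>0$,
\begin{equation}\label{subh}
z^2\Delta\log q_\delta\ge c_\delta\,q^2\qquad\text{where }\,q\ge1+\delta .
\end{equation}
To localize, let $P$ be the position vector and define
$$
h=\log\frac{1+|P|^2}{z}>0 .
$$
The sublevel sets of $h$ in $\Sigma$ are compact, because $\Sigma$ is closed in $\{z>0\}$. From $\Delta|P|^2=4$ and \eqref{logs} we obtain $z|\nabla h|\le3$ and $z^2\Delta h\le5$. Hence, for $L\ge1$, the function $\chi=1-h/L$ satisfies
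\begin{equation}\label{cut}
z^2\Delta\log\chi=-\frac{z^2\Delta h}{L\chi}-\frac{z^2|\nabla h|^2}{L^2\chi^2}\ge-\frac{14}{L\chi^2}\qquad\text{on }\,\{h<L\}.
\end{equation}
Suppose that $q_\delta\chi$ is positive somewhere. Then it attains its maximum at a point of $\{h<L\}$ where $k>0$, and at this point $\Delta\log(q_\delta\chi)\le0$. By \eqref{subh} and \eqref{cut}, either $q<1+\delta$ or $c_\delta q^2\chi^2\le14/L$ there. In all cases,
$$
q_\delta\,\chi\le\max\Big\{1+\delta,\ \sqrt{14/(c_\delta L)}\Big\}\qquad\text{on }\,\Sigma .
$$
The claim follows by letting first $L\to\infty$ and then $\delta\to0$. \hfill$\circledast$

\smallskip
{\bf Claim 2:} {\em The function $f=(u^2+|x|^2)/2$ is convex on $\R^2$.}

{\em Proof of the claim.} In the coordinates $x$, the metric of $\Sigma$ is $g_{ij}=\delta_{ij}+u_iu_j$ and its second fundamental form is $A_{ij}=\nu u_{ij}$. Hence, by Claim 1,
\begin{equation}\label{hessian}
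f_{ij}=g_{ij}+\frac{z}{\nu}A_{ij}\ge0\qquad\text{on }\,\Omega .
\end{equation}
Moreover, $f\ge|x|^2/2$ on $\R^2$, with equality outside $\Omega$. Thus the continuous function $f$ has a local supporting affine function at every point of $\R^2$, which implies that it is convex. \hfill$\circledast$

\smallskip
Finally, fix $X=(x,u(x))\in\Sigma$. The sphere tangent to $\Sigma$ at $X$ and centered on $\{z=0\}$ has radius $z/\nu$ and center $X-(z/\nu)N=(y,0)$, where $y=x+uDu=Df(x)$. The inequality $f(x')\ge f(x)+\langle y,x'-x\rangle$ can be rewritten as
\begin{equation}\label{hemi}
u(x')^2\ge\frac{u(x)^2}{\nu(X)^2}-|x'-y|^2\qquad\text{for all }\,x'\in\R^2 .
\end{equation}
This is the last assertion of the theorem. \qed

\subsection{The horospherical parametrization}
For $X\in\Sigma$, let $\mathcal{B}_X$ be the closed ball which is tangent to $\Sigma$ at $X$ from below and tangent to the plane $\{z=0\}$ from above. It is a horoball of $\h^3$. Its radius $U$ and its point of contact $(G,0)$ with the plane are given by
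\begin{equation}\label{defUG}
U=\frac{z}{1+\nu},\qquad (G,0)=X-U(N+\partial_z).
\end{equation}
We also introduce
$$
p=\frac{\nabla z}{1+\nu},\qquad S=UA,\qquad m=Uk .
$$
Then $S$ is symmetric and trace-free, and by \eqref{basic} and Theorem \ref{teoC},
\begin{equation}\label{mbound}
|p|^2=\frac{1-\nu}{1+\nu},\qquad S^2=m^2I,\qquad m\le\frac{\nu}{1+\nu}\le\frac12 .
\end{equation}
Let $\Pi$ be the reflection of $\R^3$ across the plane orthogonal to $N+\partial_z$. It sends $N$ to $-\partial_z$, so it maps $T_X\Sigma$ isometrically onto $\R^2$.

\begin{lemma}\label{lemG}
The map $G$ is a diffeomorphism from $\Sigma$ onto $\Omega$, and
\begin{equation}\label{dG}
\di G=\Pi\circ(I+S),\qquad\nabla U=(I+S)p .
\end{equation}
In particular, $G$ has Jacobian $1-m^2$. If we regard $U$ as a function of $y=G(X)\in\Omega$, then
$$
DU=\Pi p\qquad\text{and}\qquad 0<U(y)\le\dist(y,\partial\Omega).
$$
Consequently, the extension of $U$ by zero is $1$-Lipschitz on $\R^2$.
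\end{lemma}

\begin{proof}
The formula for $\nabla U$ follows from $\nabla\nu=-A\nabla z$. For $v\in T_X\Sigma$, differentiating \eqref{defUG} gives
$$
\di G(v)=(I+S)v-\frac{\langle(I+S)v,\partial_z\rangle}{1+\nu}\,(N+\partial_z)=\Pi(I+S)v .
$$
This proves \eqref{dG} and shows, by \eqref{mbound}, that $G$ is a local diffeomorphism.

Since $U<z/\nu$, the set $\mathcal{B}_X\setminus\{X\}$ lies in the open ball of radius $z/\nu$ which appears in \eqref{hemi}. Therefore
\begin{equation}\label{inside}
\mathcal{B}_X\setminus\{X,(G,0)\}\subset\mathcal{E}.
\end{equation}
Projecting vertically, we see that the open disc of radius $U$ centered at $G$ is contained in $\Omega$. Hence $G\in\Omega$ and $U\le\dist(G,\partial\Omega)$.

If $G(X)=G(X')$, then the two horoballs are nested, say $\mathcal{B}_X\subset\mathcal{B}_{X'}$. As $X$ has positive height and $X\notin\mathcal{E}$, \eqref{inside} forces $X=X'$. So $G$ is injective.

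Given $y\in\Omega$, consider the balls which are tangent to $\{z=0\}$ at $(y,0)$ from above. The small ones lie in $\mathcal{E}\cup\{(y,0)\}$, and their union contains the open half-space. Thus, as the radius increases, there is a first one that meets $\Sigma$, at some point $X$. This ball is $\mathcal{B}_X$, so $y=G(X)$ and $G$ is surjective.

Lastly, \eqref{dG} gives $\di U(v)=\langle p,(I+S)v\rangle=\langle\Pi p,\di G(v)\rangle$. Hence $DU=\Pi p$ and $|DU|<1$.
\end{proof}

\section{The density of the domain}\label{sec4}

\subsection{A divergence identity}
We shall apply the divergence theorem to the vector field $UV$ on $\Sigma$, where
\begin{equation}\label{defV}
V=\frac74\,p+F(\nu)\,Sp,\qquad F(\nu)=\frac{(1-\nu)(3+2\nu)}{4\nu}.
\end{equation}
The coefficients are chosen so that a square can be completed. To this end, set
$$
w=\frac34\,p+\Big(\frac74+F\Big)Sp,\qquad K(\nu)=\frac14+2\nu-\frac{\nu^2}{3},
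$$
and note that $K\ge1/4$ on $[0,1]$.

\begin{lemma}\label{lemdiv}
The following identities hold on $\Sigma$:
\begin{align}
\diver_\Sigma(UV)&=\frac43|w|^2+\big(1-m^2+Km^2\big)|p|^2,\label{div1}\\
(I+S)V&=w+(1+Fm^2)\,p.\label{div2}
\end{align}
\end{lemma}

\begin{proof}
Identity \eqref{div2} follows from $S^2=m^2I$. By \eqref{basic} and \eqref{logs},
$$
\diver_\Sigma p=\langle Ap,p\rangle,\qquad Ap=-\nabla\log(1+\nu),\qquad\diver_\Sigma(Ap)=k^2 .
$$
Together with $\nabla U=(I+S)p$, these give
\begin{align*}
\diver_\Sigma(Up)&=|p|^2+2\langle Sp,p\rangle,\\
\diver_\Sigma(USp)&=\diver_\Sigma(U^2Ap)=2\langle Sp,p\rangle+(1+2|p|^2)\,m^2,\\
\langle\nabla\nu,USp\rangle&=-(1+\nu)\,m^2|p|^2 .
\end{align*}
By \eqref{mbound} we have $(1-\nu)(1+2|p|^2)=(3-\nu)|p|^2$. Therefore
$$
\diver_\Sigma(UV)=\frac74|p|^2+2\Big(\frac74+F\Big)\langle Sp,p\rangle+F_1\,m^2|p|^2,
$$
where
$$
F_1=\frac{(3+2\nu)(3-\nu)}{4\nu}-(1+\nu)F'=\frac{3}{4\nu^2}+\frac3\nu+\frac54 .
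$$
On the other hand,
$$
\frac43|w|^2=\frac34|p|^2+2\Big(\frac74+F\Big)\langle Sp,p\rangle+\frac43\Big(\frac74+F\Big)^2m^2|p|^2
$$
and
$$
\frac43\Big(\frac74+F\Big)^2=\frac43\Big(\frac{3}{4\nu}+\frac32-\frac\nu2\Big)^2=\frac{3}{4\nu^2}+\frac3\nu+2-2\nu+\frac{\nu^2}{3}=F_1+1-K .
$$
Subtracting, we obtain \eqref{div1}.
\end{proof}

\begin{lemma}\label{lemalg}
There exists a constant $\Lambda<9/4$ such that, for all $\nu\in(0,1]$ and $0\le m\le\nu/(1+\nu)$,
\begin{equation}\label{alg}
\frac34+\frac{(1+Fm^2)^2}{1-m^2+Km^2}\le\Lambda\,(1-m^2).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\nu$, the left-hand side is a convex function of $m^2$, since the fraction is the square of an affine function divided by a positive affine function. The right-hand side is affine in $m^2$. It is therefore enough to check the two endpoints. At $m=0$ we only need $\Lambda\ge7/4$. At $m=\nu/(1+\nu)$, multiplying by $(1+\nu)^2$, we see that \eqref{alg} becomes
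\begin{equation}\label{alg2}
\frac34(1+\nu)^2+\frac{a^2}{b}\le\Lambda\,(1+2\nu),
\end{equation}
where
\begin{align*}
a&=(1+\nu)^2+\nu^2F=1+\tfrac{11}{4}\nu+\tfrac34\nu^2-\tfrac12\nu^3,\\
b&=1+2\nu+\nu^2K=1+2\nu+\tfrac14\nu^2+2\nu^3-\tfrac13\nu^4 .
\end{align*}
Both sides of \eqref{alg2} are continuous on $[0,1]$. By compactness, it suffices to prove the strict inequality there for $\Lambda=9/4$. This amounts to $a^2<bc$, with $c=\frac32+3\nu-\frac34\nu^2$. Expanding,
\begin{align*}
16\,bc&=24+96\nu+90\nu^2+36\nu^3+85\nu^4-40\nu^5+4\nu^6,\\
16\,a^2&=16+88\nu+145\nu^2+50\nu^3-35\nu^4-12\nu^5+4\nu^6 .
\end{align*}
Hence
\begin{align*}
16\,(bc-a^2)&=8+8\nu-55\nu^2-14\nu^3+120\nu^4-28\nu^5\\
&=(8\nu+11\nu^2)(1-\nu)^2+28\nu^4(1-\nu)+\Big(9\nu^2-\frac{25}{9}\Big)^2+\frac{23}{81},
\end{align*}
which is positive on $[0,1]$.
\end{proof}

\subsection{The energy inequality}
Let $r=|y|$, and let $e_r,e_\tau$ be the radial and the angular unit vector fields on $\R^2\setminus\{0\}$. We write $U_\tau=\langle DU,e_\tau\rangle$.

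\begin{lemma}\label{lemenergy}
For every compactly supported Lipschitz function $\psi=\psi(r)$ which is constant near the origin,
\begin{equation}\label{energy}
\int_{\R^2}U_\tau^2\,\psi^2\,\di y\le\Lambda\int_{\R^2}U^2|D\psi|^2\,\di y .
\end{equation}
\end{lemma}

\begin{proof}
By approximation we may assume that $\psi$ is smooth. We identify functions on $\Omega$ with functions on $\Sigma$ by means of $G$. Let $T=\Pi^{-1}(UD\psi)$, so that $U\nabla\psi=(I+S)T$ by \eqref{dG}. For the vector field $Y=\psi^2UV$, Lemma \ref{lemdiv} gives
$$
\diver_\Sigma Y=\frac43\psi^2|w|^2+2\psi\langle T,w\rangle+\psi^2\big(1-m^2+Km^2\big)|p|^2+2\psi\,(1+Fm^2)\langle T,p\rangle .
$$
The sum of the first two terms is at least $-\frac34|T|^2$. Next, let $p_r$ and $p_\tau$ be the components of $p$ along $\Pi^{-1}e_r$ and $\Pi^{-1}e_\tau$. By Lemma \ref{lemG} we have $p_\tau=U_\tau$. Since $\psi$ is radial, $|\langle T,p\rangle|=|T||p_r|$. Using $K\ge0$ and completing the square in $\psi p_r$, we find that the sum of the last two terms is at least
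$$
(1-m^2)\,\psi^2U_\tau^2-\frac{(1+Fm^2)^2}{1-m^2+Km^2}\,|T|^2 .
$$
By \eqref{mbound} and Lemma \ref{lemalg}, we conclude that
\begin{equation}\label{pointwise}
\diver_\Sigma Y\ge(1-m^2)\big(\psi^2U_\tau^2-\Lambda U^2|D\psi|^2\big)\qquad\text{on }\,\Sigma\setminus\{G=0\}.
\end{equation}

It remains to integrate. Since $m\le\nu$, the function $Fm$ is bounded, and hence so are $V$ and $w$. It follows that $\diver_\Sigma Y$ is bounded and that $|Y|\le CU$. Moreover, $Y$ vanishes outside $\{|G|\le R\}$ for some $R$, and this set has finite area because $1-m^2\ge3/4$.

Let $\eta:\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For $\delta>0$, the set $\{U\ge\delta\}\cap\overline{B}_R$ is a compact subset of $\Omega$. Thus $\eta(U/\delta)Y$ has compact support in $\Sigma$, and
$$
\left|\int_\Sigma\eta(U/\delta)\diver_\Sigma Y\right|=\left|\int_\Sigma\frac{\eta'(U/\delta)}{\delta}\,\langle\nabla U,Y\rangle\right|\le C'\,\big|\{0<U\le2\delta\}\cap B_R\big| .
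$$
The right-hand side tends to zero with $\delta$. Hence $\int_\Sigma\diver_\Sigma Y=0$. Since $1-m^2$ is the Jacobian of $G$, integrating \eqref{pointwise} gives \eqref{energy}.
\end{proof}

\subsection{Proof of Theorem \ref{teoD}}
Fix $\beta$ with $\sqrt\Lambda<\beta<3/2$ and set $\vartheta=\pi/\beta>2\pi/3$.

If $U_\tau=0$ almost everywhere, then $\Omega=\{U>0\}$ is rotationally invariant. Being connected and unbounded, it contains the complement of a disc, and there is nothing to prove. Otherwise, we can choose $r_0\ge1$ such that
$$
c_0=\int_{B_{r_0}}U_\tau^2\,\di y>0 .
$$
Let $\theta(r)\in[0,2\pi]$ be the angular measure of $\Omega\cap\partial B_r$. Define
$$
\sigma(r)=\begin{cases}\min\{\vartheta/\theta(r),\,2\}&\text{if }\,r>r_0\,\text{ and }\,\theta(r)<2\pi,\\ 0&\text{otherwise},\end{cases}
$$
with the convention $\vartheta/0=\infty$. If $\theta(r)<2\pi$, then $\Omega\cap\partial B_r$ is a union of arcs of length at most $r\theta(r)$, and $U$ vanishes at their endpoints. Wirtinger's inequality on each arc yields
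\begin{equation}\label{wirt}
\frac{\beta^2\sigma(r)^2}{r^2}\int_{\partial B_r}U^2\le\int_{\partial B_r}U_\tau^2\qquad\text{for all }\,r>0 .
\end{equation}

For $R>r_0$, we apply Lemma \ref{lemenergy} to $\psi=\varphi\chi$, where
$$
\varphi(r)=\exp\Big(-\int_0^r\sigma(s)\,\frac{\di s}{s}\Big)
$$
and $\chi$ equals $1$ on $[0,R]$, vanishes on $[2R,\infty)$ and is affine in between. Since $\Lambda<\beta^2$, Young's inequality gives
$$
\Lambda|D\psi|^2\le\frac{\beta^2\sigma^2}{r^2}\,\psi^2+C_1\varphi^2|D\chi|^2,\qquad C_1=\frac{\Lambda\beta^2}{\beta^2-\Lambda}.
$$
By \eqref{wirt}, the contribution of the first term to the right-hand side of \eqref{energy} is at most the integral of $U_\tau^2\psi^2$ over $\R^2\setminus B_{r_0}$. As $\psi=1$ on $B_{r_0}$ and $\varphi$ is non-increasing, we are left with
$$
c_0\le C_1\frac{\varphi(R)^2}{R^2}\int_{B_{2R}}U^2\,\di y\le C_2\,\varphi(R)^2R^2,
$$
where in the last step we used that $U$ is $1$-Lipschitz. Taking logarithms,
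\begin{equation}\label{sigma}
\int_{r_0}^R\sigma(r)\,\frac{\di r}{r}\le\log R+C_3 .
\end{equation}

Finally, observe that $\theta\ge\vartheta(2-\sigma)$ on $(r_0,\infty)$. This is obvious if $\sigma=2$. If $\theta=2\pi$ it holds because $\vartheta\le\pi$, and if $\sigma=\vartheta/\theta$ it follows from $\sigma^{-1}\ge2-\sigma$. Therefore, by \eqref{sigma},
$$
\int_{\Omega\cap(B_R\setminus B_1)}\frac{\di x}{|x|^2}\ge\int_{r_0}^R\theta(r)\,\frac{\di r}{r}\ge\vartheta\Big(2\log\frac{R}{r_0}-\log R-C_3\Big)=\vartheta\log R-C .
$$
Enlarging $C$, the inequality also holds for $1\le R\le r_0$. \qed

\subsection{Proof of Theorem \ref{teoA}}
Suppose that there are three disjoint admissible pairs. Adding the corresponding inequalities of Theorem \ref{teoD}, we get
$$
2\pi\log R=\int_{B_R\setminus B_1}\frac{\di x}{|x|^2}\ge3\vartheta\log R-C\qquad\text{for all }\,R\ge1 .
$$
This is impossible, because $3\vartheta>2\pi$. \qed

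\section{Graphs of sublinear growth}\label{sec5}

In this section $n\ge2$ is arbitrary. The hyperbolic distance $d$ between two points $X,Y$ of heights $z(X),z(Y)$ satisfies
$$
\cosh d=1+\frac{|X-Y|^2}{2z(X)z(Y)} .
$$
We shall look for a pair of nearest points on two disjoint graphs, after replacing $z$ by a quadratic polynomial $\zeta$ that localizes the problem.

\subsection{A two-point maximum principle}
Let $\zeta$ be a quadratic polynomial on $\R^{n+1}$, with constant Hessian $Q$ of operator norm $|Q|$. For $X\ne Y$ in $\{\zeta>0\}$, we set
$$
\rho=|X-Y|,\qquad\omega=\frac{X-Y}{\rho},\qquad a_1=\frac{\zeta(X)}{\rho},\qquad a_2=\frac{\zeta(Y)}{\rho},
$$
and $\Phi(X,Y)=\log(a_1a_2)$. The gradients of $\Phi$ in $X$ and in $Y$ are $v_1/\zeta(X)$ and $v_2/\zeta(Y)$, where
$$
v_1=D\zeta(X)-2a_1\omega,\qquad v_2=D\zeta(Y)+2a_2\omega .
$$
Let $\mathcal{R}$ be the reflection across $\omega^\perp$, and let $Z=(X+Y)/2$. Since $\zeta$ is quadratic,
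\begin{equation}\label{mid}
a_1-a_2=\langle D\zeta(Z),\omega\rangle,\qquad D\zeta(X)=D\zeta(Z)+\frac\rho2Q\omega,\qquad D\zeta(Y)=D\zeta(Z)-\frac\rho2Q\omega .
\end{equation}
Substituting these in the definitions of $v_1$ and $v_2$, we obtain
\begin{equation}\label{vv}
v_1-\mathcal{R}v_2=\frac\rho2\big(Q\omega+\mathcal{R}Q\omega\big),\qquad
|v_1|^2=|D\zeta(X)|^2+4a_1a_2-2\zeta(X)\langle Q\omega,\omega\rangle,
\end{equation}
and the analogous formula for $|v_2|^2$.

\begin{lemma}\label{lemtwo}
Let $\Sigma_1,\Sigma_2\subset\R^{n+1}$ be minimal hypersurfaces. Suppose that the restriction of $\Phi$ to $\Sigma_1\times\Sigma_2$ has a local maximum at $(X,Y)$, and that $v_1,v_2\ne0$ there. Then
$$
\frac{\Delta_{\Sigma_1}\zeta(X)}{\zeta(X)}+\frac{\Delta_{\Sigma_2}\zeta(Y)}{\zeta(Y)}\le\frac{8|Q|^2}{|v_1|^2}.
$$
\end{lemma}

\begin{proof}
Let $\{e_i\}$ and $\{f_i\}$ be orthonormal bases of $T_X\Sigma_1$ and $T_Y\Sigma_2$. The first order conditions say that $N_j=v_j/|v_j|$ is normal to $\Sigma_j$, that is,
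\begin{equation}\label{first}
\frac{\langle D\zeta(X),e_i\rangle}{\zeta(X)}=\frac2\rho\langle\omega,e_i\rangle,\qquad
\frac{\langle D\zeta(Y),f_i\rangle}{\zeta(Y)}=-\frac2\rho\langle\omega,f_i\rangle .
\end{equation}
We differentiate $\Phi$ twice along the geodesic of $\Sigma_1\times\Sigma_2$ with velocity $(e_i,f_i)$, and we sum over $i$. The terms containing the second fundamental forms add up to zero by minimality. Using \eqref{first}, we get
\begin{align*}
\frac{\Delta_{\Sigma_1}\zeta(X)}{\zeta(X)}+\frac{\Delta_{\Sigma_2}\zeta(Y)}{\zeta(Y)}
&\le\frac{2}{\rho^2}\sum_{i=1}^n\Big(2\langle\omega,e_i\rangle^2+2\langle\omega,f_i\rangle^2+|e_i-f_i|^2-2\langle\omega,e_i-f_i\rangle^2\Big)\\
&=\frac{2}{\rho^2}\sum_{i=1}^n|e_i-\mathcal{R}f_i|^2 .
\end{align*}
Let $O$ be a rotation of a $2$-plane containing $N_1$ and $\mathcal{R}N_2$ such that $ON_1=\mathcal{R}N_2$, extended by the identity on the orthogonal complement. Choose $e_1$ in this plane and $f_i=\mathcal{R}Oe_i$. Then the last sum equals $|N_1-\mathcal{R}N_2|^2$. By \eqref{vv},
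$$
|N_1-\mathcal{R}N_2|\le\frac{2|v_1-\mathcal{R}v_2|}{|v_1|}\le\frac{2\rho|Q|}{|v_1|},
$$
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{teoB}}
Let $M(R)$ be the maximum of $u_1$ and $u_2$ on $\{|x|\le R\}$, and suppose to the contrary that $M(R)/R\to0$ along a sequence $R\to\infty$. Replacing $\Omega_j$ by a component of $\{u_j>c\}$ and $u_j$ by $u_j-c$, for a small $c>0$, we may assume that $\overline\Omega_1\cap\overline\Omega_2=\emptyset$. Let $\Sigma_1,\Sigma_2$ be the two graphs.

Fix $X_0\in\Sigma_1$ and $Y_0\in\Sigma_2$, and define the positive constants $c_0,c_1,\delta$ by
$$
c_0(c_0+2)=\frac{z(X_0)z(Y_0)}{4|X_0-Y_0|^2},\qquad c_1=\frac{c_0}{2+2c_0},\qquad\delta=\frac{c_1^2}{50}<\frac1{200}.
$$
We take $R$ in the sequence so large that $M=M(R)$ and $\eps=M/R$ satisfy
\begin{equation}\label{epssmall}
4\eps\le\min\Big\{\frac{c_0}{5},\frac1{10}\Big\},\qquad 8n\eps^2\le\delta c_1^2,
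\end{equation}
and we consider the polynomial
$$
\zeta(x,z)=z+\frac{\delta z^2}{2M}-\frac{2M|x|^2}{R^2}.
$$
Enlarging $R$ if necessary, we may assume that $X_0,Y_0\in\{|x|<R\}$ and that $\zeta\ge z/2$ at these two points. On the cylinder $\{|x|\le R,\ 0\le z\le M\}$ we have
\begin{equation}\label{zeta}
\zeta\le2M,\qquad 1\le\partial_z\zeta\le1+\delta,\qquad|D_x\zeta|\le4\eps,\qquad|D\zeta|\le2,\qquad|Q|\le\frac\delta M .
\end{equation}
Moreover, $\zeta\le0$ on its bottom and on its lateral boundary. The sets
$$
\mathcal{K}_j=\big\{(x,z):x\in\overline\Omega_j,\ |x|\le R,\ 0\le z\le u_j(x)\big\},\qquad j\in\{1,2\},
$$
are compact, disjoint and contained in this cylinder. Hence $\zeta_+(X)\zeta_+(Y)/|X-Y|^2$ attains a positive maximum on $\mathcal{K}_1\times\mathcal{K}_2$, at a pair $(X,Y)$ of points lying in $\{|x|<R,\ z>0\}$. From now on, all quantities are evaluated at this pair.

\smallskip
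{\bf Claim 1:} {\em We have $X\in\Sigma_1$ and $Y\in\Sigma_2$. Moreover, $|v_j|^2\ge1/2$, and $v_j$ is a positive multiple of the upward normal of $\Sigma_j$.}

{\em Proof of the claim.} By \eqref{vv} and \eqref{zeta}, $|v_j|^2\ge1-4\delta\ge1/2$. Thus the gradient of $\Phi$ in either variable does not vanish, and neither point can lie strictly below its graph. Since $\Phi$ is maximized over the two subgraphs, each gradient is normal to the corresponding graph and points upwards. \hfill$\circledast$

\smallskip
{\bf Claim 2:} {\em We have $a_1,a_2\ge c_0$, and the horizontal part of $\omega$ has length at least $3/5$.}

{\em Proof of the claim.} Comparing with $(X_0,Y_0)$ gives $a_1a_2\ge c_0(c_0+2)$, while \eqref{mid} and \eqref{zeta} give $|a_1-a_2|\le2$. Hence $a_1,a_2\ge c_0$.

Exchanging the two graphs if necessary, we may assume that $\omega_z=\langle\omega,\partial_z\rangle\ge0$. By Claim 1 we have $\langle v_1,\partial_z\rangle>0$, and so $2a_1\omega_z<1+\delta$. On the other hand, \eqref{mid} and \eqref{zeta} yield
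$$
a_1>a_1-a_2\ge\omega_z-4\eps\ge\omega_z-\tfrac1{10}.
$$
If $\omega_z>4/5$, then $2a_1\omega_z>28/25>1+\delta$, a contradiction. Thus $\omega_z\le4/5$. \hfill$\circledast$

\smallskip
{\bf Claim 3:} {\em Both $\Delta_{\Sigma_1}\zeta(X)$ and $\Delta_{\Sigma_2}\zeta(Y)$ are at least $\delta c_1^2/(2M)$.}

{\em Proof of the claim.} By Claim 2, \eqref{epssmall} and \eqref{zeta}, the horizontal part of $v_j$ has length at least $\frac65a_j-4\eps\ge a_j$, whereas $|v_j|\le2+2a_j$. On $\Sigma_j$, the norm $|\nabla z|$ is the length of the horizontal part of the unit normal. Therefore, at the point under consideration,
$$
|\nabla z|\ge\frac{a_j}{2+2a_j}\ge c_1 .
$$
Since $\Sigma_j$ is minimal, $\Delta_{\Sigma_j}\zeta$ is the trace of $Q$ over the tangent space. Using \eqref{epssmall} once more,
$$
\Delta_{\Sigma_j}\zeta\ge\frac\delta M|\nabla z|^2-\frac{4nM}{R^2}\ge\frac{\delta c_1^2-4n\eps^2}{M}\ge\frac{\delta c_1^2}{2M},
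$$
as claimed. \hfill$\circledast$

\smallskip
By Claim 1, Lemma \ref{lemtwo} applies at $(X,Y)$. Combining it with Claim 3 and \eqref{zeta}, we obtain
$$
\frac{\delta c_1^2}{2M^2}\le\frac{16\,\delta^2}{M^2},
$$
that is, $\delta\ge c_1^2/32$. This contradicts the choice $\delta=c_1^2/50$ and proves the theorem. \qed

\end{document}
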